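\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\G{\mathbf{G}}
\def\PG{\overline{G}}
\def\SL{{\sf SL}}
\def\SU{{\sf SU}}
\def\PU{{\sf PU}}
\def\Aut{{\sf Aut}}
\def\rk{{\sf rk}}
\def\vol{{\sf vol}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cH{\mathcal{H}}
\numberwithin{equation}{section}

\begin{document}

\title[Simple groups acting on fields]
{Actions of simple groups over local fields on fields of finite transcendence degree}
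\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study actions of an isotropic simple group over a non-archimedean local field $k$ on extensions $F$ of $\C$ in which compact open subgroups have finitely generated fixed fields. Nothing is assumed about ramification or indeterminacy. If $k$ has positive, very good characteristic, there is no such action. If $k$ is $p$-adic, the transcendence degree of $F$ is at least the rank of the group, with equality only for fields of automorphic functions on the ball. For split groups we obtain the bound of Zimmer's conjecture.

\medskip
\noindent{\sc R\'esum\'e.} Nous \'etudions les actions admissibles d'un groupe simple isotrope sur un corps local non archim\'edien $k$ sur les extensions $F$ de $\C$. Il n'en existe aucune si la caract\'eristique de $k$ est positive et tr\`es bonne. Si $k$ est $p$-adique, le degr\'e de transcendance de $F$ majore le rang du groupe, et l'\'egalit\'e caract\'erise les corps de fonctions automorphes sur la boule.
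\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Transcendental Galois theory and Zimmer's program}

Two problems meet in this article.

The first comes from the Galois theory of Piatetski-Shapiro and Shafarevich \cite{PSS}. The automorphism group of an extension $F/\C$ of finite transcendence degree is locally compact and totally disconnected. One would like to know which groups arise in this way, and to what extent they come from automorphic functions. We use the following finiteness condition.

\begin{defi}
Let $G$ be a totally disconnected, locally compact group. A {\bf $G$-field} is an extension $F$ of $\C$ with a faithful action of $G$ by $\C$-automorphisms, such that
\begin{itemize}
\item every element of $F$ has an open stabilizer;
\item the fixed field $F^K$ is finitely generated over $\C$ for one, hence for every, compact open subgroup $K$.
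\end{itemize}
The {\bf dimension} of $F$ is its transcendence degree over $\C$.
\end{defi}

The extension $F/F^K$ is then Galois with group $K$. If $X$ is a normal projective model of $F^K$, each element of $G$ defines an algebraic correspondence of $X$. These correspondences may ramify, contract divisors, and have indeterminacy points. We say that $F$ is {\bf almost unramified} if only finitely many prime divisors of $X$ ramify in $F$; this depends neither on $X$ nor on $K$.

Every second countable profinite group is a Galois group over $\C(x)$. So no restriction on $G$ can be read from a compact open subgroup alone.

The second problem is Zimmer's conjecture, according to which a lattice of large rank has only finite actions on compact manifolds of small dimension. We refer to \cite{BFH} for diffeomorphisms, to \cite{Ca} for automorphisms of K\"ahler manifolds, and to \cite{CX} for birational transformations. Simple groups over local fields act by correspondences rather than by maps, and for them the question is whether the dimension of a $G$-field is bounded below by the rank of $G$.

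\subsection{Examples: Shimura and Drinfeld towers}

\begin{eg}\label{eg:shimura}
Let $D$ be a bounded symmetric domain, $G$ a non-compact simple $p$-adic Lie group, and $\Lambda\subset \Aut(D)^0\times G$ an irreducible arithmetic lattice. For each compact open subgroup $K$ of $G$, the quotient $(\Lambda\cap K)\backslash D$ is a quasi-projective variety; here $\Lambda$ is identified with its projection to $G$. Let $F_\Lambda$ be the union of the function fields of these varieties, inside the field of meromorphic functions on $D$. The action of $\Lambda$ extends by continuity to $G$, and $F_\Lambda$ is a $G$-field of dimension $\dim D$.
\end{eg}

\begin{eg}\label{eg:drinfeld}
Over a base field of characteristic $p$, connected Drinfeld modular varieties \cite{Dr} give in the same way an action of $\SL_n(\mathbf{F}_q(\!(t)\!))$ on a field of dimension $n-1$.
\end{eg}

\subsection{Groups and numerical invariants}\label{par:groups}

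Throughout, $k$ is a non-archimedean local field of residue characteristic $p$, and $\G$ is a simply connected, absolutely almost simple $k$-group with $\rk_k(\G)\geq 1$. We write
$$G=\G(k),\qquad \PG=G/\text{center}.$$
The group $\PG$ is simple as an abstract group (see \cite{Ma}, chapter I). Nothing is lost by considering $\PG$-fields, since the fixed field of the center in a $G$-field is a $\PG$-field of the same dimension.

Let $v(\G)$ be the least codimension of a proper subalgebra in the complex simple Lie algebra of the same absolute type as $\G$. Let $o(\G)$ be the least cardinality of a non-zero orbit of the relative Weyl group in its reflection representation. For split groups these numbers are as follows, with $r\geq 2$ in types $B$, $C$ and $r\geq 4$ in type $D$.
$$
\begin{array}{c|cccccccc}
 & A_r & B_r,\,C_r & D_r & G_2&F_4&E_6&E_7&E_8\\ \hline
v & r & 2r-1 & 2r-2 & 5&15&16&27&57\\
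o & r+1 & 2r & 2r & 6&24&27&56&240
\end{array}
$$
In general $o(\G)>\rk_k(\G)$, and $v(\G)\geq \rk_k(\G)$ with equality only for $\G=\SL_n$. The number $v(\G)$ is the bound in Zimmer's conjecture for the split real group of the same type.

The prime $p$ is {\bf very good} for $\G$ if $p\nmid r+1$ in type $A_r$; $p>2$ in types $B$, $C$, $D$; $p>3$ in types $G_2$, $F_4$, $E_6$, $E_7$; and $p>5$ in type $E_8$.

\subsection{Main results}

The first theorem says that example \ref{eg:drinfeld} has no counterpart over $\C$, even birationally and even in a larger dimension.

\begin{thmA}
Suppose that $k$ has characteristic $p>0$, and that either $p$ is very good for $\G$, or $\G=\SL_n$. Then there is no $\PG$-field.
\end{thmA}

The second one answers Zimmer's question for $p$-adic groups.

\begin{thmB}
Suppose that $k$ has characteristic zero, and let $F$ be a $\PG$-field of dimension $d$. Then
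$$d\geq \min\{v(\G),o(\G)\}\geq \rk_k(\G).$$
In particular, $d\geq v(\G)$ if $\G$ is split. If $d=\rk_k(\G)$, then $\G=\SL_{d+1}$ and $F$ is isomorphic to the field $F_\Lambda$ of an irreducible arithmetic lattice $\Lambda\subset\PU(d,1)\times\PG$.
\end{thmB}

\begin{rem}
The bound is attained for the split groups of types $A_r$, $B_r$, $D_r$, $E_6$ and $E_7$, over every $p$-adic field. This is checked in section \ref{chap:compl}, where we also list the cases that remain open.
\end{rem}

\subsection{Organization of the paper}

The main difficulty is that $F$ may a priori ramify along infinitely many divisors.

\smallskip\noindent(1) Section \ref{chap:ram} shows that, if this happens, there is a divisor whose inertia is generated by a unipotent element $\gamma$, and which is almost invariant under the centralizer of $\gamma$.

\smallskip\noindent(2) In positive characteristic, this produces an infinite abelian group of finite exponent acting birationally on the divisor. This is impossible (section \ref{chap:charp}).

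\smallskip\noindent(3) In characteristic zero, it forces the degrees of the correspondences to grow exponentially. On a split torus, the growth rate is governed by at most $d$ weights, which the Weyl group permutes. Hence $d\geq o(\G)$ (section \ref{chap:char0}).

\smallskip\noindent(4) When $F$ is almost unramified, section \ref{chap:I} realizes its monodromy group as a lattice in a real Lie group of holomorphic transformations. Section \ref{chap:II} applies the arithmeticity theorem and concludes.

\subsection{Notes and references}

Ihara \cite{Ih} introduced these fields for $d=1$ and $\G=\SL_2$ over a $p$-adic field. His definition requires them to be almost unramified, and he identified them with example \ref{eg:shimura}. Related results are in \cite{Mo} for \'etale correspondences of curves, in \cite{Ro} for general automorphism groups of fields, and in \cite{GC} for $p$-adic lattices acting on manifolds. We have not seen the two questions above stated for arbitrary $G$-fields, and we know of no published result that covers theorem A or theorem B.

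Section \ref{chap:ram} uses the fact that the set of divisors of a model is almost invariant, as Cantat and Cornulier do for birational groups \cite{CC}. Proposition \ref{pro:weights} is a version for correspondences of the rank bound of Dinh and Sibony \cite{DS}, which Cantat applied to lattices in \cite{Ca}. The use of Siu's inequality to control degrees follows Dang \cite{Da}, and the rescaling in lemma \ref{lem:balance} is that of Gurvits and Samorodnitsky \cite{GS}. Sections \ref{chap:I} and \ref{chap:II} follow the strategy of Nadel \cite{Na}, Frankel \cite{Fr}, and Farb and Weinberger \cite{FW}, who treat compact manifolds. They rely on theorems of Cadorel, Deng and Yamanoi \cite{CDY,DY}.

\section{Valuations and ramification}\label{chap:ram}

From now on, $F$ is a $\PG$-field of dimension $d$. We let $G$ act on $F$ through $\PG$.

\subsection{The group $G$}\label{par:G}

Fix a closed embedding $\G\subset\SL_N$ in which a maximal $k$-split torus $\mathbf{S}$ is diagonal. For a matrix $x$, let $|x|$ be the largest absolute value of its entries. Put
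$$K=\{g\in G\,;\ |g-1|\leq \delta\},$$
with $\delta<1$ so small that $K$ meets the center trivially, and is torsion free if $k$ has characteristic zero. This is a compact open pro-$p$ subgroup, and it is Zariski dense in $\G$.

Choose $\varpi\in k$ with $0<|\varpi|<1$; in characteristic zero we take $\varpi=p$. Let $A\simeq\Z^{\rk_k(\G)}$ be the group of all $\lambda(\varpi)$, where $\lambda$ is a cocharacter of $\mathbf{S}$.

\begin{lem}\label{lem:chains}
There exist $C\geq 1$ and a compact symmetric set $\Sigma=K\Sigma K$ containing $K$ with the following property. For every matrix $x$ and all $g,h\in G$, there is a chain $g=g_0,g_1,\dots,g_n=h$ with $g_{i+1}\in\Sigma g_i$ and
$$|g_ixg_i^{-1}|\leq C\max\{|gxg^{-1}|,\,|hxh^{-1}|\}\quad\text{for all } i.$$
\end{lem}

\begin{proof}
By the Cartan decomposition, $hg^{-1}=\theta_1a\theta_2$ with $a\in A$ and $\theta_1,\theta_2$ in a fixed compact set. For any non-zero matrix $y$, the function $b\mapsto\log|byb^{-1}|$ on $A$ is a maximum of affine functions whose linear parts belong to a fixed finite set. So it extends to a convex function on $A\otimes\R$, with a Lipschitz constant independent of $y$. Apply this to $y=\theta_2gxg^{-1}\theta_2^{-1}$. The chain consists of $g$, then the points $b\theta_2g$ where $b\in A$ follows the segment from the origin to $a$ at bounded distance and by bounded steps, and finally $h$.
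\end{proof}

\subsection{Divisorial valuations}

Let $L=F^K$, and let $X$ be a normal projective model of $L$. Let $\cV$ be the set of valuations of $F$, up to equivalence, whose restriction to $L$ is divisorial. These are the non-trivial valuations of $F/\C$ whose residue field $\C(w)$ has transcendence degree $d-1$. Hence $G$ acts on $\cV$, by $(gw)(f)=w(g^{-1}f)$.

Let $P_w$ be the stabilizer of $w$ in $G$, and $I_w$ the kernel of the action of $P_w$ on $\C(w)$. Both are closed subgroups. We shall use classical ramification theory, in residue characteristic zero, for the extensions $F/F^{K'}$ with $K'$ compact and open:
\begin{itemize}
\item $K'$ is transitive on the valuations above a given valuation of $F^{K'}$;
\item $P_w\cap K'$ surjects onto the Galois group of the residual extension;
\item the image of $I_w\cap K'$ in $\PG$ is procyclic.
\end{itemize}
Every compact subgroup of $G$ lies in a compact open one. So every compact subgroup of $I_w$ has procyclic image in $\PG$.

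Let $\cS\subset\cV$ be the set of valuations lying above a prime divisor of $X$. The $K$-orbits in $\cS$ correspond to these divisors. Put
$$s(w)=\max\{|\gamma-1|\,;\ \gamma\in I_w\cap K\}.$$
The maximum is attained at any topological generator of $I_w\cap K$. The function $s$ is $K$-invariant, and it vanishes exactly when $w$ is unramified over $L$.

\begin{lem}\label{lem:finite}
Each of the following sets is contained in finitely many $K$-orbits:
\begin{itemize}
\item[a.-] $\{w\in\cS\,;\ s(w)\geq\epsilon\}$, for $\epsilon>0$;
\item[b.-] $\{w\in\cS\,;\ \Sigma w\not\subset\cS\}$.
\end{itemize}
\end{lem}

\begin{proof}
The valuations in (a) ramify in the finite extension of $L$ defined by the open normal subgroup $\{g\in K\,;\ |g-1|<\epsilon\}$.

For (b), cover $\Sigma$ by finitely many cosets $Kg$. The sets $\cS$ and $g^{-1}\cS$ consist of the valuations above the prime divisors of two normal projective models of the fixed field of $K\cap g^{-1}Kg$. Two such models have the same prime divisors, up to finitely many.
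\end{proof}

\subsection{Infinitely many branch divisors}

We denote by $\overline{\langle\gamma\rangle}$ the closed subgroup generated by $\gamma$, and by $Z_G(\gamma)$ the centralizer of $\gamma$.

\begin{pro}\label{pro:unipotent}
Suppose that $F$ is not almost unramified. There exist $w\in\cS$, a unipotent element $\gamma\neq1$ of $K$, and $\epsilon>|\gamma-1|$, such that:
\begin{itemize}
\item[a.-] if $g\in G$ and $|g\gamma g^{-1}-1|<\epsilon$, then $gw\in\cS$ and $I_{gw}\cap K=\overline{\langle g\gamma g^{-1}\rangle}$;
\item[b.-] if $K_\gamma$ is the normalizer of $\overline{\langle\gamma\rangle}$ in $K$, then $P_w\cap K\subset K_\gamma$, and $Z_G(\gamma)w$ is contained in finitely many $K_\gamma$-orbits.
\end{itemize}
\end{pro}

\begin{proof}
Let $\cT=\{w\in\cS\,;\ 0<s(w)<\epsilon_0\}$. By lemma \ref{lem:finite}, $\cT$ contains infinitely many $K$-orbits, and if $\epsilon_0$ is small enough,
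$$\sigma w\in\cS\quad\text{and}\quad \sigma(I_w\cap K)\sigma^{-1}\subset I_{\sigma w}\cap K\qquad(w\in\cT,\ \sigma\in\Sigma).$$
In particular $s(\sigma w)>0$. If $\sigma w$ also belongs to $\cT$, the same inclusion for $\sigma^{-1}$ gives
\begin{equation}\label{eq:inertia}
\sigma(I_w\cap K)\sigma^{-1}=I_{\sigma w}\cap K.
\end{equation}

Make $\cT$ into a graph by joining $w$ to $\sigma w$ whenever both lie in $\cT$ and $\sigma\in\Sigma$. Its connected components are $K$-invariant. Let $\partial\cT$ be the set of $w\in\cT$ with $\Sigma w\not\subset\cT$. Each such $w$ has a translate $\sigma w\in\cS$ with $s(\sigma w)\geq\epsilon_0$. So $\partial\cT$ is a finite union of $K$-orbits, and $s\geq\epsilon_1$ on $\partial\cT$ for some $\epsilon_1>0$.

Every component of $\cT$ meets $\partial\cT$. Otherwise it would contain a full orbit $Gw$, and by \eqref{eq:inertia} all conjugates of $I_w\cap K$ would lie in $K$. This contradicts the simplicity of $\PG$. Hence there are finitely many components, and one of them contains infinitely many $K$-orbits. The infimum of $s$ on this component is $0$.

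Fix $w$ in this component, and a topological generator $\gamma$ of $I_w\cap K$. Let $\Omega$ be the set of endpoints of chains $1=g_0,\dots,g_n$ with $g_{i+1}\in\Sigma g_i$ and $g_iw\in\cT$ for all $i$. By \eqref{eq:inertia}, every $g\in\Omega$ satisfies
$$I_{gw}\cap K=\overline{\langle g\gamma g^{-1}\rangle},\qquad s(gw)=|g\gamma g^{-1}-1|.$$
So the conjugates of $\gamma$ accumulate at $1$. Looking at the characteristic polynomial, we see that $\gamma$ is unipotent.

Put $\epsilon=\epsilon_1/C$, and choose $h\in\Omega$ with $|h\gamma h^{-1}-1|<\epsilon$. If $|g\gamma g^{-1}-1|<\epsilon$, lemma \ref{lem:chains} joins $h$ to $g$ by a chain along which $|g_i\gamma g_i^{-1}-1|<\epsilon_1$. If $g_i\in\Omega$, then $g_iw\notin\partial\cT$, so $g_{i+1}\in\Omega$. Thus $g\in\Omega$. Replacing $(w,\gamma)$ by $(hw,h\gamma h^{-1})$, we get (a).

The group $P_w\cap K$ normalizes $I_w\cap K=\overline{\langle\gamma\rangle}$. For $z\in Z_G(\gamma)$, assertion (a) gives $zw\in\cS$ and $I_{zw}\cap K=\overline{\langle\gamma\rangle}$. By lemma \ref{lem:finite}, these valuations lie in finitely many $K$-orbits. An element of $K$ which maps one of them to another normalizes $\overline{\langle\gamma\rangle}$. This proves (b).
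\end{proof}

\section{Positive characteristic: torsion and residue fields}\label{chap:charp}

We need two known results.

\begin{thm}[Springer, see \cite{Mc}]\label{thm:springer}
If $k$ has very good characteristic for $\G$, there is a $\G$-equivariant isomorphism $\beta$, defined over $k$, from the nilpotent cone of the Lie algebra onto the unipotent variety of $\G$.
\end{thm}

For $\SL_n$, the map $\beta(\eta)=1+\eta$ has this property in every characteristic.

\begin{thm}[Prokhorov and Shramov \cite{PrS}, with \cite{Bi}; see also \cite{Gu}]\label{thm:rank}
Let $E$ be a finitely generated extension of $\C$. There is an integer $m$ such that every finite group of $\C$-automorphisms of $E$ is generated by $m$ elements.
\end{thm}

\begin{pro}\label{pro:charp}
Under the assumptions of theorem A, every $\PG$-field is almost unramified.
\end{pro}

\begin{proof}
Suppose not, and take $w$, $\gamma$, $K_\gamma$ as in proposition \ref{pro:unipotent}. Write $\gamma=\beta(\eta)$, and let $B$ be the group generated by the elements $\beta(t\eta)$, $t\in k^*$. These elements have the same centralizer as $\gamma$, so $B$ is central in $Z_G(\gamma)$. It is a unipotent abelian group, hence its exponent is a power of $p$. It is unbounded because $t\mapsto\beta(t\eta)$ is a closed embedding of the affine line.

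Since $\gamma$ has finite order, $K'=K\cap Z_G(\gamma)$ has finite index in $K_\gamma$. So $Bw$ meets finitely many $K'$-orbits. As $B$ commutes with $K'$, it permutes these orbits, and a subgroup $B_0$ of finite index preserves $K'w$. Therefore $P'=P_w\cap B_0K'$ satisfies
$$P'/(P_w\cap K')\simeq B_0K'/K'=:Q,$$
and $Q$ is an infinite abelian $p$-group of finite exponent.

The group $P_w\cap K'$ has finite index in $P_w\cap K$. So its fixed field $E$ in $\C(w)$ is finitely generated over $\C$, and $Q$ acts on $E$. An element of $P'$ which is trivial on $E$ acts on $\C(w)$ as some element of $P_w\cap K'$ does. The kernel of the action of $Q$ on $E$ is therefore the image of $P'\cap I_w$.

A finite subgroup of this kernel is the image of a compact pro-$p$ subgroup of $I_w$. The latter embeds in $\PG$, because the center of $G$ has order prime to $p$; so it is procyclic. The kernel is thus locally cyclic and of finite exponent, hence finite.

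We obtain an infinite abelian $p$-group of finite exponent acting faithfully on $E$. It contains $(\Z/p\Z)^m$ for every $m$, contradicting theorem \ref{thm:rank}.
\end{proof}

\section{Characteristic zero: degrees and weights}\label{chap:char0}

\subsection{Degrees of correspondences}

Consider the normal projective models $Y$ of the fields $F^{K'}$, for $K'$ open in $K$, and the direct limit of their real N\'eron--Severi spaces under pull-back. The group $G$ acts on this limit, and preserves nef, big and pseudo-effective classes. We write $\alpha\leq\alpha'$ when $\alpha'-\alpha$ is pseudo-effective.

For classes defined on a model $Y$ of $F^{K'}$, put
$$(\alpha_1\cdots\alpha_d)=[K:K']^{-1}(\alpha_1\cdots\alpha_d)_Y.$$
This does not depend on $Y$, and it is $G$-invariant because $G$ is unimodular. Siu's inequality (\cite{La}, theorem 2.2.15) states that
\begin{equation}\label{eq:siu}
\alpha\leq d\,\frac{(\alpha\cdot\zeta^{d-1})}{(\zeta^d)}\,\zeta
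\end{equation}
if $\alpha$ is nef and $\zeta$ is nef and big.

Let $\xi$ be the class of an ample line bundle on $X$, and
$$c(g)=d\,\frac{(g\xi\cdot\xi^{d-1})}{(\xi^d)}.$$
Then $g\xi\leq c(g)\xi$. It follows that $c(g)\geq1$ and $c(gh)\leq c(g)c(h)$. Hence
$$\nu(g)=\lim_{n\to\infty}\frac1n\log c(g^n)$$
exists and is invariant under conjugacy. On the abelian group $A$, it is subadditive and positively homogeneous. So it extends to a Lipschitz function on $A\otimes\R$, which is invariant under the Weyl group.

\subsection{Weights}

\begin{lem}\label{lem:balance}
Let $\alpha_0,\dots,\alpha_d$ be nef and big classes. There are positive numbers $t_0,\dots,t_d$ such that, for every nef and big class $\zeta$, some pair $i\neq j$ satisfies
$$1\leq\frac{t_i\,(\alpha_i\cdot\zeta^{d-1})}{t_j\,(\alpha_j\cdot\zeta^{d-1})}\leq d^2.$$
\end{lem}

\begin{proof}
The function $((\sum t_i\alpha_i)^d)$ is at least $\max_i t_i^d(\alpha_i^d)$. So it has a minimum on the set $\{t_i>0,\ \prod t_i=1\}$. At this minimum, the class $\alpha=\sum t_i\alpha_i$ satisfies
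$$t_i(\alpha_i\cdot\alpha^{d-1})=\frac{(\alpha^d)}{d+1}\quad\text{for all }i.$$
By \eqref{eq:siu}, $t_i\alpha_i\leq\frac{d}{d+1}\alpha$, that is,
$$t_i\alpha_i\leq d\sum_{j\neq i}t_j\alpha_j.$$
Intersect with $\zeta^{d-1}$, and take for $i$ and $j$ the indices of the two largest numbers $t_l(\alpha_l\cdot\zeta^{d-1})$.
\end{proof}

\begin{pro}\label{pro:weights}
Outside a set of measure zero, the differential of $\nu:A\otimes\R\to\R$ takes at most $d$ values. If $d<o(\G)$, then $\nu$ vanishes on $A$.
\end{pro}

\begin{proof}
We write $A$ additively. Fix $y_0,\dots,y_d\in A\otimes\Q$. For $n=m!$ with $m$ large, apply lemma \ref{lem:balance} to the translates of $\xi$ by the elements $ny_i$ of $A$, and call $t_i(n)$ the resulting numbers. Along a subsequence, $\frac1n\log(t_j(n)/t_i(n))$ converges to some $c_{ij}\in[-\infty,\infty]$ for all $i\neq j$.

Let $x\in A\otimes\Q$, and let $\zeta$ be the translate of $\xi$ by $nx$. Then
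$$(\alpha_i\cdot\zeta^{d-1})=c(ny_i-nx)\,(\xi^d)/d.$$
Letting $n$ tend to infinity, we find a pair $i\neq j$ with
$$\nu(y_i-x)-\nu(y_j-x)=c_{ij}.$$
By continuity, such a pair exists for every $x\in A\otimes\R$. The differential of a Lipschitz function vanishes almost everywhere on each of its level sets. Hence, for almost every $x$, two of the $d+1$ differentials $D\nu(y_i-x)$ are equal.

Suppose that the essential range of $D\nu$ has more than $d$ points. Then there are sets $E_0,\dots,E_d$ of positive measure whose images under $D\nu$ are pairwise disjoint. If each $y_i$ is a rational point close enough to a density point of $E_i$, the intersection of the sets $y_i-E_i$ has positive measure. This is a contradiction.

The essential range is invariant under the Weyl group. If $d<o(\G)$, it is therefore $\{0\}$, and $\nu=0$.
\end{proof}

\subsection{Ramification forces exponential growth}

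\begin{pro}\label{pro:char0}
If $k$ has characteristic zero and $d<o(\G)$, then $F$ is almost unramified.
\end{pro}

\begin{proof}
Suppose not, and take $w$, $\gamma$, $K_\gamma$ as in proposition \ref{pro:unipotent}. Write $\gamma=\exp\eta$. The Jacobson--Morozov theorem gives a $k$-cocharacter $\lambda$ with ${\rm Ad}(\lambda(t))\eta=t^2\eta$. Put $a=\lambda(p)$; this element is conjugate to an element of $A$. By proposition \ref{pro:weights}, it is enough to prove that $\nu(a^{-1})>0$.

Since $a^j\gamma a^{-j}=\gamma^{p^{2j}}$, the valuations $w_j=a^jw$, $j\geq0$, belong to $\cS$, and
\begin{equation}\label{eq:same}
I_w\cap a^{-j}Ka^j=\overline{\langle\gamma\rangle}.
\end{equation}
Let $D_j\subset X$ be the prime divisor below $w_j$, and $\deg D_j\geq1$ its degree with respect to $\xi$. The numbers $s(w_j)$ are positive and tend to $0$, so each divisor occurs finitely many times in this sequence. Fix a left Haar measure on $P_w$, and put
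$$\mu_j=\vol(P_w\cap a^{-j}Ka^j).$$

\smallskip\noindent{\sl Lower bound.} The normalizer of the line $k\eta$ lies in the parabolic subgroup defined by $\lambda$. On this subgroup, the conjugations by $a^j$, $j\geq 0$, are equicontinuous at $1$. So there is an open subgroup $K'$ of $K_\gamma$ with $a^jK'a^{-j}\subset K$ for all $j\geq0$. Consider the groups
$$Q_j=\exp(p^{-2j}\Z_p\eta)\,K'\subset a^{-j}Ka^j,\qquad Q=\bigcup_jQ_j.$$
The index of $K'$ in $Q_j$ is finite, and at least a positive constant times $p^{2j}$.

By proposition \ref{pro:unipotent}(b), $Qw$ is a finite union of $K'$-orbits. Thus $Q=K'T(P_w\cap Q)$ for a finite set $T\subset Q$, and $Q_j=K'T(P_w\cap Q_j)$ as soon as $T\subset Q_j$. This gives
$$[Q_j:K']\leq\sum_{t\in T}\,[P_w\cap Q_j:P_w\cap t^{-1}K't].$$
The groups $P_w\cap t^{-1}K't$ do not depend on $j$. They are commensurable with $P_w\cap K$, hence open in $P_w$. It follows that
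\begin{equation}\label{eq:lower}
\mu_j\geq C_0\,p^{2j}\quad\text{for some } C_0>0.
\end{equation}

\smallskip\noindent{\sl Upper bound.} Fix $n\geq1$, and put $g=a^n$ and $K_n=K\cap g^{-1}Kg$. Choose a normal projective model $Y$ of $F^{K_n}$ with morphisms $\pi_1,\pi_2:Y\to X$ induced by the inclusion of $L$ and by $g^{-1}$. Then $\pi_2^*\xi=g^{-1}\xi$. The class $2c(g^{-1})\pi_1^*\xi-\pi_2^*\xi$ is big, so it is represented by an effective real Cartier divisor. For every prime divisor $D\subset Y$ outside its support,
\begin{equation}\label{eq:restrict}
(\pi_2^*\xi)^{d-1}\cdot D\leq(2c(g^{-1}))^{d-1}\,(\pi_1^*\xi)^{d-1}\cdot D.
\end{equation}

For $j$ large, this applies to the center $D$ of $w_j$ on $Y$. We have $\pi_1(D)=D_j$ and $\pi_2(D)=D_{j+n}$. By \eqref{eq:same}, both maps are unramified along $D$. The degrees of $D\to D_j$ and $D\to D_{j+n}$ are therefore the indices of $P_{w_j}\cap K_n$ in $P_{w_j}\cap K$ and in $P_{w_j}\cap g^{-1}Kg$. Their ratio is $\mu_j/\mu_{j+n}$. So \eqref{eq:restrict} reads
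$$\mu_{j+n}\deg D_{j+n}\leq(2c(a^{-n}))^{d-1}\,\mu_j\deg D_j .$$

Iterating and comparing with \eqref{eq:lower}, we get $p^{2n}\leq(2c(a^{-n}))^{d-1}$. This holds for all $n$, so $(d-1)\,\nu(a^{-1})\geq2\log p>0$.
\end{proof}

\section{Almost unramified fields: Part I}\label{chap:I}

In this section and the next one, $k$ has any characteristic and $F$ is almost unramified. We regard $K$ as a subgroup of $\PG$, and we allow ourselves to shrink it.

By purity of the branch locus, $L$ has a smooth quasi-projective model $U$ whose normalizations $U_{K'}$ in the fields $F^{K'}$, $K'\subset K$, are \'etale over $U$. They correspond to a representation
$$\rho:\pi_1(U)\to K$$
whose image $\Gamma$ is dense in $K$. Let $M\to U$ be the Galois covering with group $\Gamma$. The elements of $F$ are meromorphic functions on $M$.

\subsection{Reduction to big monodromy}\label{par:big}

One says that $\rho$ is {\bf big} if $\rho$ has infinite image on the fundamental group of the normalization of every positive dimensional subvariety through a very general point.

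Koll\'ar's Shafarevich map (\cite{Ko}, theorem 4.1) is a dominant rational map $U\dashrightarrow Y$ with connected general fibers. It contracts a subvariety through a very general point if and only if this image is finite. Let $F'$ be the algebraic closure of $\C(Y)$ in $F$.

The defining property is not affected by shrinking $U$ or by passing to finite \'etale covers. So $(F')^{K'}$ is the function field of the Shafarevich variety of $U_{K'}$, and it depends only on the extension $F/F^{K'}$. Consequently $F'$ is $\PG$-invariant.

After shrinking $U$ and $Y$, the map $U\to Y$ is a topological fiber bundle. The image under $\rho$ of the fundamental group of a fiber is a finite normal subgroup of $\Gamma$. It is trivial, because $\Gamma$ is Zariski dense. So $\rho$ comes from a representation of $\pi_1(Y)$. This representation is big, and the corresponding tower of \'etale covers of $Y$ has function field $F'$.

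Thus $F'$ is an almost unramified $\PG$-field, of dimension at most $d$, and $F'=F$ if the dimensions agree. {\sl Until the end of \S\ref{par:arith}, we replace $F$ by $F'$, and assume that $\rho$ is big.}

\begin{thm}[\cite{CDY} in characteristic zero, \cite{DY} in positive characteristic]\label{thm:lgt}
Let $U$ be a smooth complex quasi-projective variety. If $\pi_1(U)$ has a big linear representation over some field, whose image has a semi-simple Zariski closure, then $U$ is of log general type.
\end{thm}

\subsection{A good compactification}

The next lemma is a standard construction; compare \cite{Br}.

\begin{lem}\label{lem:model}
After shrinking $K$, one can take $U=X\setminus\Delta$, with $X$ smooth and projective and $\Delta$ a simple normal crossing divisor, in such a way that every divisorial valuation of $L$ centered in $\Delta$ has infinite inertia in $K$.
\end{lem}

\begin{proof}
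Start with any simple normal crossing compactification. The local monodromy groups at the points of $\Delta$ are finitely generated and abelian, and they form finitely many conjugacy classes. Replace $K$ by an open normal subgroup which avoids their non-trivial torsion elements, and $X$ by a model dominating the previous one. The local monodromy groups are now torsion free.

At a point where $\Delta=\{z_1\cdots z_m=0\}$, the local monodromy is a morphism $\Z^m\to K$. The inertia of a divisorial valuation $u$ centered there is generated by the image of $(u(z_1),\dots,u(z_m))$. The kernels of these morphisms cut out compatible rational subcones in the cone complex of $(X,\Delta)$. Take a regular projective subdivision in which these subcones are unions of cones, and perform the corresponding toroidal modification \cite{KKMS}.

Each new cone meets the kernel in a convex union of faces, hence in a face. This face is spanned by the rays with trivial monodromy. Remove the corresponding components from $\Delta$. Then $\rho$ extends across them, and the conclusion holds.
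\end{proof}

\subsection{The stabilizer of a leaf}

The inverse limit of the spaces $U_{K'}(\C)$ is $K\times_\Gamma M$. Its path components, the {\bf leaves}, are the translates of $M$, and they are indexed by $K/\Gamma$.

Let $g\in\PG$. For $K'$ small, $g$ induces an isomorphism between dense Zariski open subsets of $U_{K'}$ and $U_{gK'g^{-1}}$, and a compatible homeomorphism between their preimages in the inverse limit. A leaf stays connected when a proper analytic subset is removed. So $\PG$ acts on the set of leaves.

Let $\Lambda$ be the stabilizer of the leaf $M$. Then
$$\PG=K\Lambda,\qquad\Lambda\cap K=\Gamma.$$
Hence $\Lambda$ is countable and dense in $\PG$, and $\Gamma$ has infinite index in it. Each $\lambda\in\Lambda$ induces an isomorphism $\phi_\lambda$ between the complements of two proper analytic subsets of $M$. These maps form a faithful action which induces the given action on $F$.

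\begin{lem}\label{lem:codim2}
Each $\phi_\lambda$ extends to a holomorphic map with values in $M$, defined outside an analytic subset of codimension at least $2$.
\end{lem}

\begin{proof}
The map $\phi_\lambda$ covers a rational map $U_{K'}\dashrightarrow X$, which is a morphism outside codimension $2$. If the preimage of $\Delta$ were not empty, it would contain a prime divisor of $U_{K'}$. A valuation $w$ above this divisor has trivial inertia in $K'$, while $\lambda w$ has infinite inertia in $K$ by lemma \ref{lem:model}. This is absurd, since $K'$ and $\lambda^{-1}K\lambda$ are commensurable.

So the morphism takes values in $U$. Its lift $\phi_\lambda$ to $M$ exists outside a proper analytic subset, and therefore extends.
\end{proof}

By Hartogs's theorem, $\Lambda$ acts on the holomorphic pluricanonical forms of $M$.

\subsection{An invariant volume form}

By theorem \ref{thm:lgt}, $\omega_X(\Delta)$ is the sum of an ample class and of an effective $\Q$-divisor $E$. Put $U^\circ=U\setminus E$, and let $M^\circ$ be its preimage in $M$. Following Carlson and Griffiths \cite{CG}, consider on $U$ the volume form
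$$e^{\varphi}=\frac{\epsilon\,|s_E|^2\,dV}{\prod_i|s_i|^2(\log|s_i|^2)^2},$$
where the $s_i$ define the components of $\Delta$. We identify a volume form with its local densities. For suitable hermitian metrics and small $\epsilon$, the local weight $\varphi$ is plurisubharmonic on $U$, and there is a K\"ahler form $\kappa$ on $X$ such that
\begin{equation}\label{eq:CG}
dd^c\varphi\geq\kappa\ \text{ on } U,\qquad(dd^c\varphi)^d\geq e^\varphi\ \text{ on }U^\circ.
\end{equation}
Lift $e^\varphi$ to $M$, and put
$$\Psi=\sup_{\lambda\in\Lambda}\phi_\lambda^*e^\varphi.$$
This is a measurable, $\Lambda$-invariant volume form, and $\Psi\geq e^\varphi$.

\begin{lem}\label{lem:volume}
The form $\Psi$ is locally bounded, and $\int_{\Gamma\backslash M}\Psi<\infty$.
\end{lem}

\begin{proof}
This is the Ahlfors--Schwarz lemma. Consider a local biholomorphism from the unit polydisc to $M$, and let $e^\psi$ be the pull-back of $\phi_\lambda^*e^\varphi$. By lemma \ref{lem:codim2}, $\psi$ is plurisubharmonic outside codimension $2$, hence locally bounded above. Outside the zeros of some holomorphic function $h\not\equiv0$, it is smooth and satisfies $(dd^c\psi)^d\geq e^\psi$.

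Let $e^{\pi_r}$ be the Poincar\'e volume form of the polydisc of radius $r<1$, normalized by $(dd^c\pi_r)^d=e^{\pi_r}$. We may assume that $|h|\leq1$ on this polydisc. For $t>0$, the function $\psi-\pi_r+t\log|h|$ has a maximum, at a point where $h\neq0$. There $0\leq dd^c\psi\leq dd^c\pi_r$, so $\psi\leq\pi_r$, and the maximum is at most $0$. Letting $t\to0$ and $r\to1$, we get $e^\psi\leq e^{\pi_1}$.

Apply this to the universal covers of the punctured coordinate polydiscs of $(X,\Delta)$. We find that $\Psi$ is bounded by their Poincar\'e volume forms, which are locally integrable on $X$.
\end{proof}

\subsection{Regularization}

For $n\geq 2$, let $\cH$ be the space of holomorphic sections $\sigma$ of $\omega_M^{\otimes n}$ such that
$$\int_M|\sigma|^2\,\Psi^{1-n}<\infty.$$
Since $\Psi$ is locally bounded, $\cH$ is a Hilbert space with continuous evaluations. The group $\Lambda$ acts on it by unitary operators.

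There is a constant $C_1$ such that, for any two points of $X$, some function $\chi\leq0$ with $dd^c\chi\geq-C_1\kappa$ has poles $(d+1)\log|z|^2$ at these points and is smooth elsewhere. Fix $n>C_1+2$. The manifold $M$ carries a complete K\"ahler metric. By \eqref{eq:CG}, Demailly's $L^2$ estimates \cite{De} apply on $M$ with the weight $(n-1)\varphi+\chi$. They give sections with prescribed $1$-jets at any two points of $M^\circ$, and these sections lie in $\cH$ because $\Psi\geq e^\varphi$. Thus evaluation defines an injective holomorphic immersion
$$\Phi:M^\circ\to\mathbb{P}(\cH^*),\qquad\Phi\circ\phi_\lambda=\lambda\circ\Phi.$$

\begin{pro}\label{pro:lie}
There is a connected K\"ahler manifold $M'$, containing $M^\circ$ as an open subset of full measure, on which the maps $\phi_\lambda$ extend to holomorphic isometries. The closure $H$ of $\Lambda$ in the isometry group is a Lie group acting properly on $M'$, and $\Gamma$ is a lattice in $H$.
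\end{pro}

\begin{proof}
Let $O_\lambda\subset M^\circ$ be the open set on which $\phi_\lambda$ extends to a local biholomorphism into $M^\circ$. Define $M'$ as the quotient of $\Lambda\times M^\circ$ in which $(\lambda,x)$ is identified with $(\mu,y)$ when $x\in O_{\mu^{-1}\lambda}$ and $\phi_{\mu^{-1}\lambda}(x)=y$.

Let us check that $M'$ is Hausdorff. Suppose that $x_i\in O_\lambda$ tends to $x\in M^\circ$, and that $\phi_\lambda(x_i)$ tends to $y\in M^\circ$. The analytic set
$$W=\{(x',y')\in M^\circ\times M^\circ\,;\ \lambda\Phi(x')=\Phi(y')\}$$
has dimension at least $d$ at the points $(x_i,\phi_\lambda(x_i))$, hence at $(x,y)$. Since $\Phi$ is an immersion, the germ of $W$ at $(x,y)$ is contained in the graph of a holomorphic map over each factor. So it is the graph of a local biholomorphism, which extends $\phi_\lambda$. Thus $x\in O_\lambda$ and $\phi_\lambda(x)=y$, as required.

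So $M'$ is a connected complex manifold on which $\Lambda$ acts, and $M^\circ$ has full measure in it. The pull-back of the Fubini--Study metric by $\Phi$ extends to a $\Lambda$-invariant K\"ahler metric on $M'$. The isometry group of a connected Riemannian manifold is a Lie group acting properly, and so is its closed subgroup $H$. The group $\Gamma$ is discrete in $H$, because it acts properly discontinuously on $M^\circ$.

The form $\Psi$ defines a non-zero Radon measure on $M'$. It is invariant under $\Lambda$, hence under $H$. Let $\mathcal{F}$ be a fundamental domain for $\Gamma$ in $M^\circ$; it has finite measure by lemma \ref{lem:volume}. Let $B\subset M'$ be a compact set of positive measure. For a left Haar measure on $H$,
\begin{align*}
\vol(\Gamma\backslash H)\,\Psi(B)&=\int_H\Psi(hB\cap\mathcal{F})\,dh\\
&\leq\Psi(\mathcal{F})\;\vol\{h\,;\ hB\cap B\neq\emptyset\}<\infty.
\end{align*}
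So $\Gamma\backslash H$ has finite volume. This forces $H$ to be unimodular, and $\Gamma$ is a lattice.
\end{proof}

\section{Almost unramified fields: Part II}\label{chap:II}

\subsection{Arithmeticity}\label{par:arith}

We view $\PG$ inside the adjoint group of $\G$. There, every finite index subgroup of $\Gamma$ is Zariski dense and has a trivial centralizer. Every non-trivial normal subgroup of $\Gamma$ is Zariski dense too, so it is not virtually solvable.

\begin{lem}\label{lem:normal}
Every non-trivial normal subgroup of $\Lambda$ meets $\Gamma$ non-trivially.
\end{lem}

\begin{proof}
Let $B$ be normal in $\Lambda$, with $B\cap\Gamma=1$, and let $b\in B$. For $\gamma$ in the finite index subgroup $\Gamma\cap b^{-1}\Gamma b$, the commutator $b\gamma b^{-1}\gamma^{-1}$ lies in $B\cap\Gamma$. So $b$ centralizes this subgroup, and $b=1$.
\end{proof}

Let $H^0$ be the identity component of $H$, and $R$ its largest closed, normal, amenable subgroup. Then $S=H^0/R$ is an adjoint semi-simple Lie group without compact factor.

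\begin{pro}\label{pro:arith}
The field $k$ has characteristic zero. The group $S$ is non-trivial, and each of its simple factors is a real form or the complex group of the absolute type of $\G$. The group $\Lambda_0=\Lambda\cap H^0$ is an irreducible arithmetic lattice in $S\times\PG$. Moreover $d\geq v(\G)$.
\end{pro}

\begin{proof}
The lattice $\Gamma$ has infinite index in $\Lambda$, so $H$ is not discrete and $\Lambda_0\neq1$. As $\Lambda_0$ is normal in $\Lambda$, it is dense in $\PG$. By lemma \ref{lem:normal}, the lattice $\Gamma_0=\Gamma\cap H^0$ of $H^0$ is non-trivial.

The group $\Gamma\cap R$ is a discrete amenable subgroup of a connected Lie group. It is therefore virtually solvable, by the Tits alternative. Being normal in $\Gamma$, it is trivial. Hence $S\neq1$, and $\Lambda\cap R=1$ by lemma \ref{lem:normal}.

The image of a lattice of $H^0$ in $H^0/R$ is a lattice (see \cite{Ge} for the quotient by the identity component of $R$; Borel's density theorem handles the center). So $\Gamma_0=\Lambda_0\cap K$ embeds as a lattice in $S$. Since $\Lambda_0$ is dense in $\PG$, it is a lattice in $S\times\PG$. It is finitely generated, because $\Gamma_0$ is finitely generated and $\PG$ is compactly generated. It is irreducible, because its projection to $\PG$ is injective.

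The total rank of $S\times\PG$ is at least $2$. Margulis's arithmeticity theorem (\cite{Ma}, chapter IX) applies to finitely generated irreducible lattices in such products, over arbitrary local fields. It provides a global field and an absolutely almost simple group over it, from which all the factors are obtained by completion and isogeny, and for which $\Lambda_0$ is arithmetic. One of these completions is archimedean, so the global field is a number field. This proves all assertions but the last.

The Lie algebra of $S$ embeds in that of $H$, which acts faithfully on $M'$ by real parts of holomorphic vector fields. After complexification, the complex simple Lie algebra of the type of $\G$ acts non-trivially on $M'$ by holomorphic vector fields. At some point, its isotropy subalgebra is proper and has codimension at most $d$. Hence $v(\G)\leq d$.
\end{proof}

\subsection{Proof of theorem A}

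By proposition \ref{pro:charp}, a $\PG$-field would be almost unramified. By proposition \ref{pro:arith}, $k$ would then have characteristic zero. \qed

\subsection{Proof of theorem B}

If $d<o(\G)$, then $F$ is almost unramified by proposition \ref{pro:char0}. The subfield $F'$ of \S\ref{par:big} has dimension at least $v(\G)$, by proposition \ref{pro:arith}. This proves the inequality.

Suppose now that $d=\rk_k(\G)$. Then $d<o(\G)$, so $v(\G)\leq\dim F'\leq d$. Hence $\G=\SL_{d+1}$ and $F'=F$.

The stabilizers in $H^0$ of the points of $M'$ are compact. So each $H^0$-orbit maps equivariantly onto the symmetric space of $S$, which therefore has dimension at most $2d$. The non-compact simple Lie groups of type $A_d$ and the dimensions of their symmetric spaces are
$$
\begin{array}{c|c|c|c}
\SL_{d+1}(\R)&\SL_{d+1}(\C)&\SU(a,b)&\SL_m(\mathbf{H})\\ \hline
d(d+3)/2&d(d+2)&2ab&(m-1)(2m+1)
\end{array}
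$$
where $a+b=2m=d+1$. So $S$ is simple. Either $S=\PU(d,1)$, or $d=3$ and $S$ is locally isomorphic to $\SL_2(\mathbf{H})$, whose symmetric space has dimension $5$.

In the second case, the stabilizer of a point $x\in M'$ projects onto a subgroup of codimension at most $1$ in ${\sf SO}(5)$, hence onto ${\sf SO}(5)$. But this stabilizer embeds in the unitary group of $T_xM'$, which has dimension $9<10$. So this case does not occur.

Thus $S=\PU(d,1)$. All $H^0$-orbits are open, so $H^0$ is transitive on $M'$. The equivariant map from $M'$ to the ball is a covering, hence a diffeomorphism. It follows that $R=1$. The only invariant complex structures on the ball are the usual one and its conjugate. So $M'$ is biholomorphic to the ball, $H=\PU(d,1)$, and $\Lambda=\Lambda_0$.

For every open subgroup $K'$ of $K$, the quasi-projective model $(\Lambda\cap K')\backslash M^\circ$ of $F^{K'}$ is an open subset of the ball quotient $(\Lambda\cap K')\backslash M'$. The lattice $\Lambda\cap K'$ is arithmetic and torsion free, so this inclusion is algebraic by Borel's extension theorem \cite{Bo}. It is therefore birational. Hence $F$ and $F_\Lambda$ are the same field of meromorphic functions on $M^\circ$. The two actions of $\PG$ agree on the dense subgroup $\Lambda$, so they coincide. \qed

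\section{Complements}\label{chap:compl}

\subsection{Dimension one}

Theorem B shows that the ramification hypothesis in Ihara's definition is automatic, and that no other simple $p$-adic group occurs.

\begin{cor}
Suppose that $k$ has characteristic zero, and let $F$ be a $\PG$-field of dimension $1$. Then $\G=\SL_2$, the field $F$ is almost unramified, and it is the field of automorphic functions of an irreducible arithmetic lattice in ${\sf PSL}_2(\R)\times{\sf PSL}_2(k)$.
\end{cor}

\subsection{Sharpness}

Let $\G$ be split over a $p$-adic field $k$, of type $A_r$, $B_r$, $D_r$, $E_6$ or $E_7$. The real forms
$$\SU(r,1),\quad{\sf Spin}(2r-1,2),\quad{\sf Spin}(2r-2,2),\quad E_{6(-14)},\quad E_{7(-25)}$$
act on bounded symmetric domains of dimension $v(\G)$.

Choose a totally real number field with a completion isomorphic to $k$. By a theorem of Borel and Harder \cite{BH}, some group over this field is isomorphic to $\G$ at that place, is the above real form at one real place, and is compact at the other real places. It provides an irreducible lattice as in example \ref{eg:shimura}, hence a $\PG$-field of dimension $v(\G)$. For these groups, $v(\G)$ is therefore exactly the least dimension of a $\PG$-field.

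\subsection{Remaining cases}

The restriction on $p$ in theorem A is used only through theorem \ref{thm:springer}. For the excluded primes, our proof rules out almost unramified fields but not the others.

In characteristic zero, we do not know whether a $\PG$-field of dimension $d\geq o(\G)$ can ramify along infinitely many divisors. We do not claim that the bound of theorem B is sharp for non-split groups, or for the types $C_r$ ($r\geq3$), $G_2$, $F_4$ and $E_8$.

\end{document}
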